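\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\hd}{\operatorname{H-dim}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title{Hausdorff dimension and $\sigma$ finiteness of $p$-harmonic measures\\
in arbitrary open sets when $p\le n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\hat\mu$ be the measure of a positive $p$ harmonic function that vanishes on part of
the boundary of an arbitrary open set in $\R^n$. For $p=n$ we show that $\hat\mu$ is
concentrated on a set of $\sigma$ finite $\Hm^{n-1}$ measure. This proves a conjecture of
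Akman, Lewis and Vogel. For $p<n$ we show that the dimension of $\hat\mu$ is at most
$n-1+\min\{c(n-p),1/(p+1)\}$. If $n\ge3$ and the boundary is uniformly fat, we prove that
$\sigma$ finiteness persists for $p$ slightly below $n$. This settles a second conjecture
of theirs for such boundaries.
\end{abstract}

\section{Introduction}

Let $n\ge2$. We write $B(x,r)$ for the open ball in $\R^n$, $d(x,E)$ for the distance from
$x$ to $E$, $\Hm^s$ for Hausdorff $s$ measure, and
$\Delta_pw=\dv(|\nabla w|^{p-2}\nabla w)$. A set $K$ is \emph{uniformly fat with constant
$\beta>0$} if, for some $r_0>0$, the $n$ capacity of $K\cap\bar B(x,r)$ relative to
$B(x,2r)$ is at least $\beta$ whenever $x\in K$ and $0<r\le r_0$.

Fix an open set $O$, a point $\hat z\in\partial O$ and $1<p<\infty$. Let
$\hat u\in W^{1,p}(O\cap B(\hat z,\rho))$ be a positive weak solution of
$\Delta_p\hat u=0$ such that $\zeta\hat u\in W^{1,p}_0(O\cap B(\hat z,\rho))$ for every
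$\zeta\in C_0^\infty(B(\hat z,\rho))$. Extended by zero, $\hat u$ is a subsolution in
$B(\hat z,\rho)$. Hence there is a positive measure $\hat\mu$ on $\partial O$ with
\begin{equation}\label{mu}
\int|\nabla\hat u|^{p-2}\nabla\hat u\cdot\nabla\phi\,dx=-\int\phi\,d\hat\mu,
\qquad\phi\in C_0^\infty(B(\hat z,\rho)).
\end{equation}
Our main result requires nothing of $\partial O$.

\begin{theorem}\label{T1}
If $p=n$, then $\hat\mu$ is concentrated on a set of $\sigma$ finite $\Hm^{n-1}$ measure.
\end{theorem}

Let $\hd\hat\mu$ be the infimum of those $s$ for which $\hat\mu$ is concentrated on an
$\Hm^s$ null set. Below the exponent $n$ we prove the following.

\begin{theorem}\label{T2}
There is $c=c(n)$ such that, for $1<p\le n$ and every $O$,
\[
\hd\hat\mu\le n-1+\min\Big\{c\,(n-p),\ \frac1{p+1}\Big\}.
\]
\end{theorem}

\begin{theorem}\label{T3}
Given $n\ge3$ and $\beta>0$, there is $p_0=p_0(n,\beta)\in(2,n)$ with the following
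property. If $p\ge p_0$ and $K\subset B(\hat z,\rho)\setminus O$ is compact and uniformly
fat with constant $\beta$, then $\hat\mu|_K$ is concentrated on a set of $\sigma$ finite
$\Hm^{n-1}$ measure.
\end{theorem}

\begin{corollary}\label{C1}
Let $n\ge3$.

(a) If $\partial O\cap B(\hat z,\rho)$ is uniformly fat with constant $\beta$, then
$\hat\mu$ is concentrated on a set of $\sigma$ finite $\Hm^{n-1}$ measure for all
$p\ge p_0$, where $p_0=p_0(n,\beta)<n$.

(b) For every $O$, the same holds for the restriction of $\hat\mu$ to the union of all
nondegenerate continua in $B(\hat z,\rho)\setminus O$, with $p_0=p_0(n)<n$.
\end{corollary}

We next describe earlier work. For harmonic measure in the plane, $\sigma$ finiteness is
due to Makarov \cite{M85} in simply connected domains and to Wolff \cite{W93} in general,
following the dimension bound of Jones and Wolff \cite{JW88}. Lewis \cite{L15} proved it
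for $p>2$ in simply connected planar domains. Lewis, Nystr\"om and Vogel \cite{LNV13}
proved it for $p\ge n$ in sufficiently flat Reifenberg domains. The closest result to ours
is the following.

\begin{thmA}[Akman, Lewis, Vogel \cite{ALV15}]
The measure $\hat\mu$ is concentrated on a set of $\sigma$ finite $\Hm^{n-1}$ measure if
$p>n$, and also if $p=n$ and $\partial O\cap B(\hat z,\rho)$ is uniformly fat.
\end{thmA}

In \cite{ALV17} this was extended to more general operators, still assuming fatness when
$p=n$. Two conjectures are made in \cite{ALV15}. The first is that fatness is unnecessary
when $p=n$; this is Theorem \ref{T1}. The second is that $\hd\hat\mu\le n-1$ whenever
$p\ge p_0$, for some $p_0\in(2,n)$. Corollary \ref{C1} proves it on uniformly fat
boundaries, with $p_0$ depending on $\beta$, and on the nondegenerate part of any
boundary. We do not prove it in full. The restrictions $n\ge3$ and $p_0>2$ are necessary,
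because of the snowflakes in \cite{BL05} and \cite{LNV13}.

For general $O$ and $p<n$, $p\ne2$, the only earlier bound we know is the inexplicit
estimate $n-\tau(p,n)$ recorded in \cite{ALV15}, an analogue of Bourgain's theorem
\cite{B87}. For $p=2$, Colbrook and Sadeghi \cite{CS26} recently obtained the bound
$n-2/3$ by means of supporting paraboloids. They, and independently Badger and Jain
\cite{BJ26}, also proved the better bound $n-1+e^{-2}$. So Theorem \ref{T2} is new only for
$p\neq2$. Its bound $1/(p+1)$ is a nonlinear version of the paraboloid argument of
\cite{CS26}, which in turn builds on Savin \cite{S07}.

As in \cite{JW88,W93,LNV13,ALV15}, we estimate the mean of $\log|\nabla u|$ over level
sets, using that this function is a subsolution of the linearized equation when $p\ge n$.
One needs an upper bound for the gradient. In \cite{ALV15} it is obtained by removing
stopping time balls from the domain, and that is where fatness is used. We instead replace
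$u$ by the largest subsolution lying below a function of the distance to the exceptional
set. The new function has additional mass, but only where it touches the obstacle. There
its Hessian is controlled, so the resulting error is at most a constant times the mass.
For Theorem \ref{T3} we show, by an inequality of Korn type, that the terms discarded in
the subsolution computation dominate the single negative term that appears when $p<n$.

Section \ref{S2} contains the basic estimates. Theorems \ref{T1}, \ref{T2} and \ref{T3} are
proved in Sections \ref{S3}, \ref{S4} and \ref{S5}. Section \ref{S6} says what remains
open.

\section{Basic Estimates for $p$ Subharmonic Functions}\label{S2}

From now on $1<p\le n$. The letter $c\ge1$ denotes constants depending only on $p,n$; they
can be chosen to depend only on $n$ when $p\ge3/2$.

A \emph{$p$ subharmonic} function is a locally bounded weak subsolution
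$w\in W^{1,p}_{\rm loc}$, taken in its upper semicontinuous representative
$w(x)=\operatorname{ess\,lim\,sup}_{y\to x}w(y)$. This representative is quasicontinuous.
The measure $\mu_w=\Delta_pw$ vanishes on sets of $p$ capacity zero, so bounded
quasicontinuous Sobolev functions may be used as test functions. In particular $\hat u=0$
holds $\hat\mu$ almost everywhere. For these facts, and for the comparison principle, the
Harnack and Caccioppoli inequalities and the obstacle problem, see \cite{HKM06}.

If $\Delta_pw=f$ is bounded in $B(x,2r)$, then $\nabla w$ is H\"older continuous and
\begin{equation}\label{grad}
\sup_{B(x,r)}|\nabla w|\le c\,r^{-1}\sup_{B(x,2r)}|w|+c\,(r\|f\|_\infty)^{1/(p-1)},
\end{equation}
see \cite{T84}. Where $\nabla w\ne0$, linear theory shows that $w\in W^{2,s}_{\rm loc}$ for
all $s<\infty$, and that $w$ is smooth if $f=0$.

The first lemma is a standard inequality of Kato type.

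\begin{lemma}\label{L1}
Let $w_1\le w_2$ be locally bounded quasicontinuous functions in $W^{1,p}_{\rm loc}$.
Suppose that each $\Delta_pw_i$ is a measure, bounded above or below by a locally bounded
function. Then $\Delta_pw_1\le\Delta_pw_2$ on $\{w_1=w_2\}$.
\end{lemma}

\begin{proof}
Put $Z_i=|\nabla w_i|^{p-2}\nabla w_i$ and $\phi_\epsilon=(1-(w_2-w_1)/\epsilon)_+$. Since
$(Z_2-Z_1)\cdot\nabla(w_2-w_1)\ge0$, every test function $\zeta\ge0$ satisfies
\[
\int\zeta\phi_\epsilon\,d(\Delta_pw_2-\Delta_pw_1)
\ge-\int\phi_\epsilon\,(Z_2-Z_1)\cdot\nabla\zeta\,dx .
\]
The right side tends to $0$ with $\epsilon$, because $Z_1=Z_2$ a.e.\ on $\{w_1=w_2\}$.
\end{proof}

For $u\ge0$ write $M(x,r)=\sup_{B(x,r)}u$. The next lemma and estimate \eqref{wolff} below
are local forms of results of Kilpel\"ainen and Zhong \cite{KZ03}.

\begin{lemma}\label{L2}
Let $u\ge0$ be $p$ subharmonic near $\bar B(x,2r)$. There is $c_1$, independent of
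$\theta\in(0,1/2)$, such that
\[
M(x,r)\le c_1M(x,\theta r)+c(\theta)\big(r^{p-n}\mu_u(B(x,2r))\big)^{1/(p-1)} .
\]
\end{lemma}

\begin{proof}
Take $x=0$, $r=1$ and $\kappa>M(0,\theta)$. Let $w$ equal $\kappa$ on
$\bar B(0,\theta/2)$ and be $p$ harmonic in the rest of $B(0,2)$, with the boundary values
of $u$ on $\partial B(0,2)$. Then $w\ge u$. By the maximum principle and Harnack's
inequality, $w\ge2M(0,1)/c_1$ on $\partial B(0,1)$ for a suitable $c_1$.

Suppose that $M(0,1)>c_1\kappa$. Then $w-\kappa\ge M(0,1)/c_1$ on $\partial B(0,1)$.
Comparison with a radial solution and Lemma \ref{L1} show that $\Delta_pw$ is a positive
measure on $\partial B(0,\theta/2)$, of mass at least $M(0,1)^{p-1}/c(\theta)$. Test
$\Delta_pu-\Delta_pw$ with $\min\{1,(w-u)/(\kappa-M(0,\theta))\}$. By monotonicity, this
mass is at most $\mu_u(B(0,2))$. Now let $\kappa\downarrow M(0,\theta)$.
\end{proof}

\begin{lemma}\label{L3}
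Let $u\ge0$ be $p$ subharmonic, $\alpha\ge1$ and $s=n-p+\alpha(p-1)$. Let
$E\subset\{u=0\}$ be a Borel set such that $\mu_u|_E$ is not concentrated on a set of
$\sigma$ finite $\Hm^s$ measure. Then there is a compact
$F\subset E\cap\operatorname{supp}\mu_u$ with $\mu_u(F)>0$ and
$u(y)=o(d(y,F)^\alpha)$ as $d(y,F)\to0$.
\end{lemma}

\begin{proof}
Put $\mathcal W(x,r)=\int_0^r(t^{p-n}\mu_u(B(x,t)))^{1/(p-1)}dt/t$ and let $u(x)=0$. By
Kilpel\"ainen and Mal\'y \cite{KM94}, a nonnegative $p$ superharmonic function $z$ in
$B(x,3t)$ with $-\Delta_pz=\mu_u$ satisfies
$z(x)\le c\inf_{B(x,t)}z+c\,\mathcal W(x,2t)$. With $z=M(x,3t)-u$ this gives
\[
M(x,t)\le(1-1/c)M(x,3t)+\mathcal W(x,2t).
\]
Hence $M(x,3^{-k}r)\le(1-1/c)^kM(x,r)+c\,\mathcal W(x,r)$. Insert this in Lemma \ref{L2},
with $k$ so large that $c_1(1-1/c)^k\le1/2$. We obtain
\begin{equation}\label{wolff}
M(x,r)\le c\,\mathcal W(x,4r).
\end{equation}
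The set where $\limsup_{r\to0}r^{-s}\mu_u(B(x,r))>0$ has $\sigma$ finite $\Hm^s$ measure
\cite[Theorem 6.9]{Ma95}. By Egoroff's theorem, $r^{-s}\mu_u(B(x,r))\to0$ uniformly on a
compact $F\subset E\cap\operatorname{supp}\mu_u$ of positive measure. Apply \eqref{wolff}
at the points of $F$.
\end{proof}

We shall also use the following extension. If $0\le u\le1$ is $p$ subharmonic in $B(0,5)$,
then $\max\{u,(|x|-2)_+\}$ agrees with $u$ in $B(0,2)$ and extends to a $p$ subharmonic
function on $\R^n$, again called $u$, with
\begin{equation}\label{ext}
u\ge(|x|-2)_+,\qquad u=|x|-2\ \text{ for }|x|\ge3 .
\end{equation}

Finally, let $\Delta_pw=f$ be locally bounded. On $\{\nabla w\ne0\}$ put
\[
G=|\nabla w|,\quad \nu=\nabla w/G,\quad Z=G^{p-1}\nu,\quad v=\log G,\quad
a=\nu\cdot\nabla v,\quad b=\nabla v-a\nu .
\]
With $\Pi=I-\nu\otimes\nu$, let $h=G^{-1}\Pi\,D^2w\,\Pi$ be the second fundamental form of
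the level sets. Let $H=\tr h$ and $h^\circ=h-H\Pi/(n-1)$, and set
\[
X=G^{p-2}(b-H\nu).
\]
For $f=0$ the first identity below is the computation of \cite{LNV13,ALV15}.

\begin{lemma}\label{L4}
On $\{\nabla w\neq0\}$, in the sense of distributions,
\begin{align}
\dv X&=G^{p-2}\Big(|h^\circ|^2+(p-2)|b|^2-\frac{(n-p)H^2}{(n-1)(p-1)}\Big)
-\frac{p-2}{p-1}\,\frac{Hf}{G},\label{id1}\\
\nabla v\cdot X&=G^{p-2}\Big(|b|^2+\frac{H^2}{p-1}\Big)-\frac1{p-1}\,\frac{Hf}{G},
\label{id2}\\
\nabla w\cdot X&=(p-1)Z\cdot\nabla v-f.\label{id3}
\end{align}
\end{lemma}

\begin{proof}
We have $D\nu=h+b\otimes\nu$. Thus $\dv\nu=H$, $(\nu\cdot\nabla)\nu=b$ and
$\tr((D\nu)^2)=|h|^2$. Every $W^{1,2}$ field satisfies, by mollification,
\[
\dv\big((\nu\cdot\nabla)\nu-\nu\dv\nu\big)=\tr((D\nu)^2)-(\dv\nu)^2 .
\]
Hence $\dv X=G^{p-2}(|h|^2-H^2+(p-2)(|b|^2-aH))$. Also
$\nabla v\cdot X=G^{p-2}(|b|^2-aH)$ and $\nabla w\cdot X=-G^{p-1}H$. Substitute
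$|h|^2=|h^\circ|^2+H^2/(n-1)$ and the equation $f=G^{p-1}((p-1)a+H)$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

Theorem \ref{T1} is the case $p=n$ of a quantitative estimate, which we use again in
Section \ref{S4}.

\begin{proposition}\label{P1}
Let $3/2\le p\le n$ and let $u\ge0$ be $p$ subharmonic in $B(0,5)$. Let $F\subset B(0,1)$
be compact and nonempty, and put $d=d(\cdot,F)$. If $u\le d$, and $u=o(d)$ as $d\to0$, then
\[
\mu_u(F)\le c\,(n-p).
\]
\end{proposition}

\subsection{Proof of Proposition \ref{P1}}

After dividing $u$ by $6$ and extending it, we may assume \eqref{ext} and $u\le d$ in
$\R^n$. Fix a small $\lambda>0$ and choose $\delta$ so that $u\le\lambda d$ where
$d\le\delta$. No constant below depends on $\lambda$ or $\delta$. Put
\[
\sigma=\min\{1,\ \lambda+d/\delta\},\qquad \Psi=\sigma d .
\]
Then $u\le\Psi$. Let $w$ minimize $\int_{B(0,4)}|\nabla w|^pdx$ among functions
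$w\le\Psi$ with boundary value $2$. This function is continuous and $p$ subharmonic, it is
$p$ harmonic in $\{w<\Psi\}$, and $u\le w\le2$. In particular $w=u=0$ on $F$ and
$\{w\le1\}\subset\bar B(0,3)$. By Lemma \ref{L1} and Caccioppoli's inequality,
\begin{equation}\label{mass}
\mu_u(F)\le\mu_w(F)\le\mu_w(\bar B(0,3))\le c .
\end{equation}

The obstacle $\Psi$ is the infimum of the functions $\psi(|\cdot-z|)$, where $z\in F$ and
$\psi(r)=r$ or $\psi(r)=\lambda r+r^2/\delta$. Near a point outside $F$ these are smooth,
with $p$ Laplacians bounded uniformly in $z$. An infimum of supersolutions is a
supersolution, so $\Delta_p\Psi$ is locally bounded above off $F$. By Lemma \ref{L1},
$\mu_w=f\,dx$ off $F$, where $f\ge0$ is locally bounded and vanishes outside $\{w=\Psi\}$.

At a point of $\{w=\Psi\}\setminus F$, one of these radial functions touches $w$ from
above, with $z$ a nearest point of $F$. Hence $\sigma\le G\le2\sigma$ there. At almost
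every such point we also have $D^2w\le(2\sigma/d)I$, and then $\Delta_pw\ge0$ gives
$|D^2w|\le c\sigma/d$. Therefore
\begin{equation}\label{contact}
G\ge\frac wd,\qquad \frac{w|H|}{G}\le c,\qquad f\le\frac{c\,\sigma^{p-1}}d
\qquad\text{a.e.\ on }\{f\ne0\}.
\end{equation}
From \eqref{grad}, applied in balls of radius comparable to $d$, we get
\begin{equation}\label{lip}
G\le c\,\sigma\le c\qquad\text{in }\bar B(0,3)\setminus F .
\end{equation}

Let $\eta$ be smooth and nondecreasing, with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on
$[2,\infty)$. Put $q=n-p$ and define $\Phi$ by
\[
\Phi(0)=0,\qquad\Phi'(s)=e^{qs}\,\eta(s+2-\log\lambda).
\]
Let $V=\Phi(v)$, with the value $\Phi(-\infty)$ where $G=0$. By \eqref{lip}, $V\le c$ and
$|V|\le c|v|$ in $\bar B(0,3)$. The field $\Phi'(v)X$ vanishes where $G\le\lambda/e$.

By \eqref{id1} and \eqref{id2}, both $\dv X+q\nabla v\cdot X$ and $\nabla v\cdot X$ are at
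least $-c|H|f/G$. Moreover $\Phi'(v)$ and $\Phi''(v)-q\Phi'(v)$ lie in $[0,c]$. Hence
\[
\dv(\Phi'(v)X)\ge-c\,|H|f/G .
\]
Let $g\in C_0^\infty(0,1)$ with $0\le g(s)\le s$. Multiply the last inequality by $g(w)$
and integrate. By \eqref{contact} and \eqref{mass}, the integral of the right side is at
least $-c$. On the left, integrate by parts, use \eqref{id3}, and integrate by parts again.
This gives
\begin{equation}\label{ent}
\int g'(w)\big(\Phi'(v)+(p-1)V\big)f\,dx+(p-1)\int g''(w)\,VG^p\,dx\ge-c .
\end{equation}

Fix a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on
$[3/4,\infty)$. For $0<t<1/4$ take $g(s)=\zeta(s)\int_0^s\eta(r/t)\,dr$. On
$\{w\le1/2\}$ we have $0\le g'(w)\le1$ and $V\le c$. On $\{1/2\le w\le1\}$ the functions
$g'(w)$, $g''(w)$ and $VG^p$ are bounded by $c$. So is $Vf/f$ where $f\neq0$, because
$G\ge w/d\ge1/8$ there. Thus \eqref{ent} and \eqref{mass} yield
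\begin{equation}\label{ent2}
\int(-V)\,dm_t\le c,\qquad dm_t=t^{-1}\eta'(w/t)\,G^p\,dx .
\end{equation}

For a test function $\phi$,
\[
\int\phi\,dm_t=\int\phi\,(1-\eta(w/t))\,d\mu_w+\int(1-\eta(w/t))\,Z\cdot\nabla\phi\,dx .
\]
Since $\nabla w=0$ a.e.\ on $\{w=0\}$, it follows that $m_t$ converges weakly to
$\mu_w|_{\{w=0\}}$ as $t\to0$, and its total mass is at most $c$. On the neighborhood
$\{d<\lambda\delta\}$ of $F$, \eqref{lip} gives $G\le c\lambda$. So
$-V\ge\int_{\log(c\lambda)}^0e^{qs}ds$ there, while $-V\ge-c$ elsewhere. Letting $t\to0$ in
\eqref{ent2} and using \eqref{mass}, we obtain
\[
\mu_u(F)\int_{\log(c\lambda)}^0e^{qs}\,ds\le c .
\]
As $\lambda\to0$ the integral tends to $1/q$, or to $\infty$ if $q=0$. \qed

\subsection{Proof of Theorem \ref{T1}}

Suppose the theorem fails. Lemma \ref{L3} with $\alpha=1$ gives a compact $F$ with
$\hat\mu(F)>0$ and $\hat u=o(d(\cdot,F))$. Replace $F$ by its intersection with a small
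closed ball, keeping $\hat\mu(F)>0$. After a translation, a dilation and multiplication of
$\hat u$ by a constant, Proposition \ref{P1} applies with $p=n$. It gives $\hat\mu(F)=0$, a
contradiction. \qed

\section{Proof of Theorem \ref{T2}}\label{S4}

Write $u=\hat u$ and $\mu=\hat\mu$. Let $\alpha>1$, and suppose that there is a compact
$F\subset\operatorname{supp}\mu$ with $\mu(F)>0$ and $u\le Cd^\alpha$ near $F$, where
$d=d(\cdot,F)$. We shall prove
\begin{equation}\label{alpha}
\alpha\le1+c(n-p)\quad\text{if }p\ge3/2,\qquad\qquad
\alpha\le\frac{p^2}{p^2-1}\quad\text{for all }p .
\end{equation}
Since $n-p+\alpha(p-1)=n-1+(\alpha-1)(p-1)$, Lemma \ref{L3} then gives Theorem \ref{T2}.
For $p<3/2$ the bound $n-1+c(n-p)$ is trivial once $c\ge2$.

\subsection{The first inequality in \eqref{alpha}}

For $x\in F$ and large integers $i$, put
\[
A_i(x)=\sup_{0<|y-x|<2^{-i}}\frac{u(y)}{|y-x|},\qquad
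F_{i,k}=\{x\in F:A_{i+1}(x)\le2^k<A_i(x)\},\quad k\in\mathbb Z .
\]
The sequence $A_i(x)$ is positive and nonincreasing, and $A_i(x)\le C2^{-i(\alpha-1)}$.
Hence every $x\in F$ lies in at least $(\alpha-1)N-O_x(1)$ of the sets $F_{i,k}$ with
$i\le N$.

Fix $i$ and put $r=2^{-i}$. Cover $F$ by balls $B$ of radius $r/100$, centered on $F$, whose
dilates $300B$ have bounded overlap. If $F'\subset F_{i,k}\cap B$ is compact, then
$u\le2^kd(\cdot,F')$ in $5B$. Proposition \ref{P1}, rescaled, therefore gives
\begin{equation}\label{pl1}
\mu(F_{i,k}\cap B)\le c\,(n-p)\,2^{k(p-1)}r^{n-1}.
\end{equation}
If $x\in F_{i,k}\cap B$, then $M(x,r)\ge2^kr/2$, and $M(x,\theta r)\le2^k\theta r$ for
$\theta\le1/2$. By Lemma \ref{L2} with $\theta=1/(4c_1)$,
\begin{equation}\label{pl2}
2^{k(p-1)}r^{n-1}\le c\,\mu(300B).
\end{equation}
Sum \eqref{pl1} over those $k$ for which $F_{i,k}$ meets $B$. The series is geometric and
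its terms obey \eqref{pl2}. Summing also over $B$, we get
\[
\sum_k\mu(F_{i,k})\le c\,(n-p)\,\mu(\{d\le3\cdot2^{-i}\}).
\]
The measure on the right tends to $\mu(F)$ as $i\to\infty$. Average over $i\le N$ and let
$N\to\infty$. Fatou's lemma gives $(\alpha-1)\mu(F)\le c(n-p)\mu(F)$.

\subsection{The second inequality in \eqref{alpha}}

Let $p'=p/(p-1)$. Since $p^2/(p^2-1)<p'$, we may decrease $\alpha$ and assume that
$\kappa=1-p(1-1/\alpha)>0$. After localizing and rescaling, we may also assume \eqref{ext}
and $u\le(Ad)^\alpha$ in $\R^n$, for some constant $A$. Put
\[
w(x)=\sup_z\big(u(x+z)^{1/\alpha}-A|z|\big)_+^\alpha .
\]
Then $w^{1/\alpha}$ is $A$ Lipschitz, $u\le w\le(Ad)^\alpha$, and $w$ grows linearly. The
maps $s\mapsto(s^{1/\alpha}-A|z|)_+^\alpha$ are convex and nondecreasing, so $w$ is $p$
subharmonic. Define $\tau=p'w/|\nabla w|^p$, with $\tau=\infty$ where $\nabla w=0$. Then
\begin{equation}\label{tau}
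\tau\ge w^\kappa/C\qquad\text{a.e.}
\end{equation}
By Lemma \ref{L1}, $m=\mu_w(\{w=0\})\ge\mu(F)>0$. Fix $m'>m$, and choose $s_0\in(0,1)$
with $\mu_w(\{w\le s_0\})<m'$. Let $k(s)=(1-s/s_0)_+$. We claim that, for small $t$,
\begin{equation}\label{abp}
\int_{\{\tau<t\}}k(w)\,dy\le m't .
\end{equation}

To prove this, let $\ell(z)=|z|^{p'}/(p't^{p'-1})$ and
$w_t(x)=\max_y\{w(y)-\ell(y-x)\}$. The function $w_t\ge w$ is $p$ subharmonic and locally
Lipschitz in $(x,t)$, and $\partial_tw_t=|\nabla w_t|^p/p$ a.e. Where $w_t$ is
differentiable, the maximum is attained only at
\[
y(x)=x+t|\nabla w_t|^{p-2}\nabla w_t,\qquad\text{and}\qquad
w(y(x))=w_t+t|\nabla w_t|^p/p' .
\]
As $t\to0$ we have $w_t\to w$ locally uniformly, so $\mu_{w_t}\to\mu_w$ weakly. Thus
\[
s_0^{-1}\int_{\{w_t<s_0\}}|\nabla w_t|^pdx=\int k(w_t)\,d\mu_{w_t}\le m'
\]
for small $t$. Consequently
\begin{equation}\label{abp1}
\int k(w(y(x)))\,dx\ge\int k(w_t)\,dx-\frac{m't}{p'}\ge\int k(w)\,dx-m't .
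\end{equation}

Next we show that the approximate Jacobian of $y(\cdot)$ is at least $1$ a.e. It equals
$1$ a.e.\ on $\{\nabla w_t=0\}$. Near a point where $\nabla w_t\ne0$, the function $w_t$ is
semiconvex, so we may assume that it is twice differentiable at $x$. Let
$D=D^2\ell(y-x)>0$, and let $\lambda_i\ge-1$ be the eigenvalues of $D^{-1}D^2w_t(x)$. Then
$Dy=I+D^{-1}D^2w_t$. For any matrix $L$,
\[
w(y+\xi)\le w_t(x+L\xi)+\ell(y-x+(I-L)\xi),
\]
with equality at $\xi=0$, where the right side has gradient $\nabla w_t(x)\neq0$. The
matrix $D^{-1}$ is $t$ times the derivative of $\xi\mapsto|\xi|^{p-2}\xi$ at this gradient.
Since $w$ is $p$ subharmonic, the Hessian $D'$ of the right side satisfies
$\tr(D^{-1}D')\ge0$. Take $L$ diagonal, with entries $l_i$, in a basis that diagonalizes
both $D$ and $D^2w_t$. We get
\[
\sum_i\big(l_i^2\lambda_i+(1-l_i)^2\big)\ge0\qquad\text{for all real }l_i .
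\]
This forces $\lambda_i>-1$. The choice $l_i=1/(1+\lambda_i)$ gives
$\sum_i(1+\lambda_i)^{-1}\le n$, and so $\prod_i(1+\lambda_i)\ge1$.

If $w$ is differentiable at $y=y(x)$, then $\nabla w(y)=\nabla w_t(x)$. This determines $x$,
and it shows that $w(y)-t|\nabla w(y)|^p/p'=w_t(x)\ge0$, that is, $\tau(y)\ge t$. By the
area formula, the left side of \eqref{abp1} is at most $\int_{\{\tau\ge t\}}k(w)\,dy$.
This proves \eqref{abp}.

From \eqref{abp},
\[
\int_{\{\tau\ge t\}}\frac{k(w)}\tau\,dy\le m'\log(1/t)+O(1)\qquad\text{as }t\to0 .
\]
For the reverse estimate, test $\mu_w$ with $\int_w^\infty\phi(s)\,ds$. This gives
$\int\phi(w)|\nabla w|^pdy\ge m\int\phi\,ds$ for bounded $\phi\ge0$ of compact support. By
\eqref{tau}, the last displayed integral is therefore at least
\[
\frac1{p'}\int_{\{w>(Ct)^{1/\kappa}\}}\frac{k(w)}w|\nabla w|^p\,dy
\ge\frac m{p'\kappa}\log(1/t)-O(1).
\]
Let $t\to0$ and then $m'\downarrow m$. We find $p'\kappa\ge1$, which is the inequality
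$\alpha\le p^2/(p^2-1)$. \qed

\section{Proof of Theorem \ref{T3}}\label{S5}

In this section $n\ge3$, and $c$ depends only on $n,\beta$. Theorem A covers $p>n$, so we
keep $p\le n$. By Lewis's self improvement theorem \cite{L88}, $K$ is uniformly fat with
respect to $p_1$ capacity for some $p_1=p_1(n,\beta)\in[5/2,n)$. We assume $p\ge p_1$ and
put $\vartheta=n-p_1$.

Choose a ball $B'$ with $K\subset B'$ and $\bar B'\subset B(\hat z,\rho)$. Let $U$ be $p$
harmonic in $B'\setminus K$, with $U=0$ on $K$ and $U=1$ on $\partial B'$. We may assume
$\hat u\le1$ in $B'$. Then $\hat u\le U$, and $\hat\mu|_K\le\mu_U$ by Lemma \ref{L1}. So it
suffices to prove the theorem for $\mu_U$. The notation of Lemma \ref{L4} now refers to
$U$, with $f=0$, in the connected set $\Omega=B'\cap\{U>0\}$. Put
\[
d=d(\cdot,K),\qquad\gamma=U/d,\qquad d\omega=d^{-n}dx .
\]

Decrease $r_0$ so that it is small compared with the distance from $K$ to $\partial B'$.
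Fatness has two standard consequences \cite{L88,HKM06}. For $z\in K$, $r\le r_0$,
$0<\theta<1$, and Lipschitz $\phi$ vanishing on $K$,
\begin{equation}\label{fat}
\int_{B(z,r)}|\phi|^{p_1}dx\le c\,r^{p_1}\int_{B(z,2r)}|\nabla\phi|^{p_1}dx,\qquad
M(z,\theta r)\le c\,\theta^{\alpha_0}M(z,r).
\end{equation}
Here $M$ refers to $U$, and $\alpha_0=\alpha_0(n,\beta)>0$. Interior estimates show that,
where $d\le r_0$,
\begin{equation}\label{int}
G\le c\gamma,\qquad\text{and}\qquad d\,|D^2U|\le c(N)\,G\ \text{ if }G\ge\gamma/N .
\end{equation}
Below, $C$ may depend on $U$ and on all fixed parameters, but not on $t$ or on the radii
$r,s$.

\begin{proposition}\label{P2}
There are $p_0\in(2,n)$ and $q\in(0,1)$, depending only on $n,\beta$, such that for
$p_0\le p\le n$ and all small $t>0$,
\[
\int_{\{t/2<U\le t\}}G^p\gamma^{-q}\,dx\le Ct .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{P2}}

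Given $T\ge4$, let $\mathcal N(x)$ be the set of points that can be joined to $x$ in
$\Omega$ by a path with $\int ds/d\le T$. If $d(x)\le e^{-2T}r_0$, then $d$ and $U$ vary by
at most a factor $c(T)$ on $\mathcal N(x)$. Put
\[
S(x)=\int_{\mathcal N(x)\cap\{G\ge\gamma/T\}}d^2\,(|b|^2+|h^\circ|^2)\,d\omega .
\]
Given $R\ge4$, call $x$ \emph{flat} if there is a unit vector $e$ for which, with
$x^+=x+Rd(x)e$,
\begin{itemize}
\item the ball $D_x=B(x^+,(R+\frac12)d(x))$ lies in $\mathcal N(x)$;
\item on $D_x$, both $G$ and $\gamma$ lie between $\frac34\gamma(x)$ and
$\frac43\gamma(x)$;
\item on $B_x^+=B(x^+,Rd(x)/4)$, we have $Rd(x)/2\le d\le2Rd(x)$.
\end{itemize}
In particular $G>\gamma/2$ at a flat point.

We shall use the field $\xi=G^{-(p-1)/(n-1)}\nu$. Since $(p-1)a=-H$, differentiation gives
\begin{equation}\label{xi}
D\xi=\varphi I+E,\qquad\varphi=\frac{|\xi|H}{n-1},\qquad\tr E=0,\qquad
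|E|\le c\,|\xi|\,(|b|+|h^\circ|).
\end{equation}
Writing $\partial_j\xi_i=\varphi\delta_{ij}+E_{ij}$ and commuting derivatives, we find
\begin{equation}\label{cod}
(n-1)\,\partial_j\varphi=\sum_i\partial_iE_{ij}.
\end{equation}

\begin{lemma}\label{L5}
Given $R\ge4$ and $j_0\ge1$, there are $T$ and $p_2\in[p_1,n)$, depending only on
$n,\beta,R,j_0$, with the following property. If $p_2\le p\le n$, $x\in\Omega$ and
$d(x)\le e^{-2T}r_0$, then one of the following holds.
\begin{enumerate}
\item[(i)] $S(x)\ge1/T$.
\item[(ii)] $x$ is flat.
\item[(iii)] For some integer $j\ge j_0$ we have $\omega(A_j(x))\ge2^{j\vartheta/2}$, where
$A_j(x)$ is the set of $y\in\Omega$ with
\[
2^{-j}\le\frac{d(y)}{d(x)}\le2^{1-j},\quad|y-x|\le j\,d(x),\quad
\frac1j\le\frac{U(y)}{U(x)}\le j,\quad G(y)<\frac{\gamma(y)}2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $T\to\infty$ and $p\to n$. Normalize
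them so that $x=0$ and $d(0)=U(0)=1$. Along a subsequence, the distance functions converge
to $d_\infty=d(\cdot,K_\infty)$ for a closed set $K_\infty$. The first inequality in
\eqref{fat} holds for $K_\infty$ at all radii, for functions $\phi$ that vanish near
$K_\infty$. Since $p_1<n$, this shows that $K_\infty$ is unbounded and has no isolated
point.

Let $\Omega_\infty$ be the component of $\R^n\setminus K_\infty$ containing $0$. We may
assume that the solutions converge in $C^1_{\rm loc}(\Omega_\infty)$ to a positive $n$
harmonic function $U_\infty$. The convergence is in $C^2$ near points where
$\nabla U_\infty\ne0$. Because (i) fails, $b=h^\circ=0$ at those points.

By \eqref{xi} and \eqref{cod}, the field $\xi=\nabla U_\infty/|\nabla U_\infty|^2$ has the
form $\varphi y+\xi_0$, with constant $\varphi$ and $\xi_0$, on each component of
$\{\nabla U_\infty\neq0\}$. So the gradient cannot tend to zero at a boundary point of such
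a component, and the component is all of $\Omega_\infty$. Thus $U_\infty$ is the
restriction of a function $P$ which is constant, affine, or of the form
$a_1\log|y-y_0|+a_2$.

Suppose that $0<P(z)<\infty$ for some $z\in\partial\Omega_\infty$. Choose a ball
$B(z,2r)$ on which $P$, $1/P$ and $|\nabla P|$ are bounded. Apply \eqref{fat} to
\[
\phi=1_{\Omega_\infty}\min\{1,(2^jd_\infty-1)_+\}.
\]
For large $j$ this function equals $1$ on a fixed ball in $\Omega_\infty\cap B(z,r)$. Hence
the set $\Omega_\infty\cap B(z,2r)\cap\{2^{-j}<d_\infty<2^{1-j}\}$ has $\omega$ measure at
least a fixed multiple of $2^{j\vartheta}$. On this set $G/\gamma=O(2^{-j})$. Fix a large
$j$ and pass to a compact subset. We see that (iii) holds far along the sequence, a
contradiction.

Therefore the connected set $\{0<P<\infty\}$ does not meet $\partial\Omega_\infty$, and so
it equals $\Omega_\infty$. It cannot be $\R^n$, a punctured ball or the exterior of a ball,
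since $K_\infty$ is unbounded and has no isolated point. So $\Omega_\infty$ is a half space,
and $U_\infty=d_\infty=1+e\cdot y$ there. Then (ii) holds far along the sequence, which is
again a contradiction.
\end{proof}

Fix an integer $k\ge n/\alpha_0$. With $\zeta$ as in Section \ref{S3}, put
\[
g_t(s)=\int_0^s\min\{r/t,1\}^k\,dr,\qquad g=\zeta g_t .
\]
The quotient $g_t(s)/s$ is nondecreasing. Moreover $sg_t'(s)\le(k+1)g_t(s)$, and
$g_t(\theta s)\ge\theta^{k+1}g_t(s)$ for $\theta\le1$. For $0<q\le1/2$ define
\[
W=g(U)\,\gamma^{p-2-q}d^{n-2}=g(U)\,U^{p-2-q}d^{n-p+q},\qquad dm=W\,d\omega .
\]
By \eqref{fat}, $U\le Cd^{\alpha_0}$, so $m$ is a finite measure for each $t$.

Let $\Omega_0=\Omega\cap\{d<d_0\}$, where $d_0\le e^{-2T}r_0$ is so small that $U<1/2$ on
$\mathcal N(x)$ for all $x\in\Omega_0$. For any $\epsilon>0$, the set
$\Omega\cap\{d\ge\epsilon,\ U\le3/4\}$ is compact in $\Omega$. For small $t$ it contributes
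at most $C$ to each integral below. Given $N\ge3T$, put
\[
J=\int_{\{G\ge\gamma/T\}}d^2(|b|^2+|h^\circ|^2)\,dm,\qquad
I=\int_{\{G\ge\gamma/N\}}d^2H^2\,dm,
\]
and let $B$ be the $m$ measure of the set of points of $\Omega_0$ that are not flat. All
three numbers are finite, by \eqref{int}.

\begin{lemma}\label{L6}
One can choose $R$ and $j_0$, depending only on $n,\beta$, so that the following holds with
$T,p_2$ from Lemma \ref{L5}. If $p\ge p_2$ and $n-p+q\le\vartheta/8$, then
\[
B\le c(T)\,J,\qquad I\le c(T,N)\,J+C .
\]
\end{lemma}

\begin{proof}
The weight $W$ varies by at most a factor $c(T)$ on $\mathcal N(x)$. So Fubini's theorem
gives
\begin{equation}\label{fub}
\int_{\Omega_0}S\,dm\le c(T)\,J .
\end{equation}
Hence the points satisfying (i) have $m$ measure at most $c(T)J$.

Let $x\in\Omega_0$ satisfy (iii). The points $y\in A_j(x)$ lie in $\Omega_0$, are not
flat, and satisfy $W(x)\le j^{k+n}2^{j\vartheta/8}W(y)$. Therefore
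\[
W(x)\le j^{k+n}\,2^{-3j\vartheta/8}\,m(A_j(x)).
\]
For fixed $y$ and $j$, the set of $x$ with $y\in A_j(x)$ has $\omega$ measure at most
$cj^n$. So the points satisfying (iii) have $m$ measure at most
\[
c\,B\sum_{j\ge j_0}j^{k+2n}\,2^{-3j\vartheta/8}.
\]
This is at most $B/2$ for large $j_0$, and the first inequality follows.

For the second, put
\[
\mathcal K(x)=\int_{B(x,d(x)/4)\cap\{G\ge\gamma/N\}}d^2H^2\,d\omega .
\]
By Fubini's theorem $I\le c\int_{\Omega_0}\mathcal K\,dm+C$, and by \eqref{int}
$\mathcal K\le c(N)$.

Let $x$ be flat. We use Ne\v cas's inequality \cite{N66}: on a ball, a function minus its
mean is bounded in $L^2$ by the $W^{-1,2}$ norm of its gradient. Together with \eqref{cod}
it gives
\[
\|\varphi-\varphi_{D_x}\|_{L^2(D_x)}\le c\,\|E\|_{L^2(D_x)} ,
\]
where $\varphi_{D_x}$ is the mean. The ball $D_x$ contains $B(x,d(x)/4)$ and $B^+_x$, and
$|\xi|$ is comparable to a constant on it. Compare the mean squares of $\varphi$ on these
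two balls, and recall that $d$ is comparable to $Rd(x)$ on $B_x^+$. We obtain
\begin{equation}\label{korn}
\mathcal K(x)\le c(R,T)\,S(x)+cR^{-2}\int_{B_x^+}d^2H^2\,d\omega .
\end{equation}
For $y\in B_x^+$ we have $G(y)\ge\gamma(y)/N$. Also $W(x)\le cR^{1-n}W(y)$, because
$g_t(s)/s$ is nondecreasing. For fixed $y$, the set of flat $x$ with $y\in B_x^+$ has
$\omega$ measure at most $cR^n$. Integrating \eqref{korn} and using \eqref{fub}, we get
\[
I\le c(N)\,B+c(R,T)\,J+\frac cR\,I+C .
\]
The constant in $c/R$ depends only on $n,\beta$. Choose $R\ge2c$.
\end{proof}

We now complete the proof of Proposition \ref{P2}. Let $\Phi$ be a smooth convex function
which is constant for $s\le-\log N$ and equals $s$ for $s\ge1-\log N$, with
$\Phi''\le c$. Put
\[
\ell=\log\gamma,\qquad V=\ell+\Phi(v-\ell),\qquad\chi=\Phi'(v-\ell),\qquad Q=e^{-qV}.
\]
In $\Omega_0$ we have $|\nabla\ell|\le c/d$. If $q\log N\le1$, then $Q$ is comparable to
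$\gamma^{-q}$ there, with constant $c$. Furthermore $\chi=1$ on $\{G\ge\gamma/T\}$ and
$\chi=0$ on $\{G\le\gamma/N\}$. The functions $1-\chi$ and $\Phi''(v-\ell)$ vanish outside
$\Gamma=\{G\le3\gamma/N\}$, and no point of $\Gamma$ is flat.

Since $f=0$, we have $X=\mathcal A\nabla v$, where
$\mathcal A=G^{p-2}(I+(p-2)\nu\otimes\nu)$ is positive definite. Also
$\nabla V=\chi\nabla v+(1-\chi)\nabla\ell$. Hence
\[
\dv(\chi QX)=\chi Q\dv X
+Q\big(\Phi''(v-\ell)(\nabla v-\nabla\ell)-q\chi\nabla V\big)\cdot\mathcal A\nabla v .
\]
Use \eqref{id1}, the bound $p-2\ge1/2$, and the inequality
$(\nabla v-\nabla\ell)\cdot\mathcal A\nabla v\ge-\frac14\nabla\ell\cdot\mathcal A\nabla\ell$.
For small $q$ we get, in $\Omega_0$,
\[
\dv(\chi QX)\ge QG^{p-2}\Big(\tfrac14\chi(|b|^2+|h^\circ|^2)-c(n-p+q)\chi H^2
-c\,d^{-2}1_\Gamma\Big).
\]
It follows that
\begin{equation}\label{low}
\int_\Omega g(U)\dv(\chi QX)\,dx\ge\frac J{c(T)}-c(n-p+q)I-cN^{-1/2}B-C .
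\end{equation}

On the other hand, \eqref{id3} and two integrations by parts show that the left side of
\eqref{low} equals
\begin{equation}\label{up}
-\frac{p-1}q\int_\Omega g''(U)\,QG^p\,dx
+(p-1)\int_\Omega g'(U)\,Q(1-\chi)\,Z\cdot\nabla\ell\,dx .
\end{equation}
No boundary terms arise at $K$. Indeed, by \eqref{int}, a cutoff at distance $\epsilon$
from $K$ produces errors of size at most $c(N)\,m(\{d\le2\epsilon\})$, and this tends to
$0$. The second term in \eqref{up} is at most $cN^{-1/2}B+C$. Thus
\[
\frac{p-1}q\int_\Omega g''(U)\,QG^p\,dx
\le-\frac J{c(T)}+c(n-p+q)I+cN^{-1/2}B+C .
\]
The number $T$ is already fixed. Choose $N$ large, and then $q$ and $n-p_0$ small, all
depending only on $n,\beta$. By Lemma \ref{L6}, the right side is then at most $C$.
Finally, $g''\ge0$ on $(0,1/2)$ and $g''\ge1/(ct)$ on $(t/2,t)$. The proposition follows.
\qed

\subsection{Proof of Theorem \ref{T3} and Corollary \ref{C1}}

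By \eqref{fat} and Lemma \ref{L2}, $M(z,r)^{p-1}\le cr^{p-n}\mu_U(B(z,2r))$ for $z\in K$
and small $r$. Let $\Omega_s=\Omega\cap\{s\le d<2s\}$. Covering $K$ by balls of radius $s$
with bounded overlap, we get $\int_{\Omega_s}\gamma^{p-1}dx\le Cs$ for small $s$.

On $\Omega_{s,t}=\Omega_s\cap\{t/2<U\le t\}$, the function $\gamma$ is comparable to $t/s$.
So H\"older's inequality and Proposition \ref{P2} give
\begin{equation}\label{hol}
\int_{\Omega_{s,t}}G^{p-1}dx
\le\Big(\int_{\Omega_{s,t}}G^p\gamma^{-q}dx\Big)^{1/p'}
\Big(\int_{\Omega_{s,t}}\gamma^{q(p-1)}dx\Big)^{1/p}
\le Cs\,(t/s)^{q/p'} .
\end{equation}
If the theorem failed for $\mu_U$, Lemma \ref{L3} would give a compact $F\subset K$ with
$\mu_U(F)>0$ and $U\le\epsilon(r)\,r$ on $\{d(\cdot,F)<r\}$, where $\epsilon(r)\to0$. Test
$\mu_U$ with $(1-d(\cdot,F)/r)_+$. Then sum \eqref{hol} over $s=2^{-i}r$, $i\ge1$, and over
$t=2^{-l}\epsilon(r)r$, $l\ge0$. This gives
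\[
\mu_U(F)\le\frac1r\int_{\{d(\cdot,F)<r\}}G^{p-1}dx\le C\,\epsilon(r)^{q/p'} .
\]
Letting $r\to0$ we reach a contradiction. Theorem \ref{T3} is proved.

For Corollary \ref{C1}(a), fix $z\in\partial O\cap B(\hat z,\rho)$ and a small $r$. Put
$E_0=\{z\}$ and $E_{i+1}=\partial O\cap\bigcup_{x\in E_i}\bar B(x,2^{-i}r)$. The closure
$K$ of $\bigcup_iE_i$ is compact and contains $\partial O\cap B(z,r)$. Every point of $K$
is within $2^{1-i}r$ of $E_i$. So for $x\in K$ and $s\le r$, the set $K\cap\bar B(x,s)$
contains $\partial O\cap\bar B(x',s/8)$ for some $x'\in\partial O$. Thus $K$ is uniformly
fat with constant $\beta/c(n)$, and Theorem \ref{T3} applies. Countably many such sets
cover $\partial O\cap B(\hat z,\rho)$.

For (b), let $K_i$ be the union of all continua of diameter at least $1/i$ in
$\bar B(\hat z,\rho-1/i)\setminus O$. A Hausdorff limit of continua is a continuum, so
$K_i$ is compact. A continuum joining $x$ to $\partial B(x,r)$ inside $\bar B(x,r)$ has $n$
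capacity at least $\beta(n)>0$ relative to $B(x,2r)$. Hence $K_i$ is uniformly fat with
constant $\beta(n)$. Apply Theorem \ref{T3} to each $K_i$. \qed

\section{Closing Remarks}\label{S6}

The second conjecture of \cite{ALV15} remains open for the part of $\hat\mu$ that is
carried by one point components of $B(\hat z,\rho)\setminus O$. On that part we have only
Theorem \ref{T2}. Without fatness, the exterior of a ball is a possible limit in Lemma
\ref{L5}. It corresponds to a long annulus in which the solution is almost radial. There
$b$ and $h^\circ$ nearly vanish, and nothing in the annulus compensates for the term in
$H^2$ in \eqref{id1}.

Our $p_0$ comes from a compactness argument and is not explicit. It would be interesting
to know the best value, and whether it stays bounded as $n\to\infty$. The bound $1/(p+1)$
in Theorem \ref{T2} is not sharp at $p=2$, by \cite{CS26,BJ26}. We have not examined
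whether Proposition \ref{P1} extends to the operators of \cite{ALV17}.

\end{document}
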